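\documentclass{amsproc}
\usepackage{amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ra}{\mathrm a}
\newcommand{\rn}{\mathrm n}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\sV}{\mathscr V}
\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Mean Square of $L$-functions over Quadratic Fields]{On the Mean Square of $\GL_2$ $L$-functions over Quadratic Fields and Local Smoothing for the Wave Equation}
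\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, for every cuspidal automorphic representation $\pi$ of $\GL_2$ over a real or imaginary quadratic field, we prove that the mean square of the degree-four $L$-function $L(\frac12+it,\pi)$ up to height $T$ is $O(T^{3/2+\ve})$. The standard exponent is $2$. More generally, we prove the Lindel\"of hypothesis in mean square for the twists of $\pi$ by the Gr\"ossencharakters in a rectangle of size $T\times\sqrt T$. The main tool is the local smoothing theorem for the wave equation, applied to the boundary distribution of a cusp form.
\end{abstract}

\subjclass[2020]{11F66, 11F70, 11M41, 42B20}
\keywords{$L$-functions, moments, Bianchi and Hilbert modular forms, local smoothing}
\maketitle
{\small\tableofcontents}

\section{Introduction}

The classical mean value estimates for the Riemann zeta function are the fourth moment bound and Heath-Brown's twelfth moment bound \cite{HB}:
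\[
\int_0^T|\zeta(\tfrac12+it)|^4dt\ll T^{1+\ve},\qquad \int_0^T|\zeta(\tfrac12+it)|^{12}dt\ll T^{2+\ve}.
\]
For a holomorphic cusp form $f$ on $\SL_2(\Z)$, their counterparts are due to Good \cite{Good} and Jutila \cite{Jutila}:
\[
\int_0^T|L(\tfrac12+it,f)|^2dt\ll T^{1+\ve},\qquad \int_0^T|L(\tfrac12+it,f)|^{6}dt\ll T^{2+\ve}.
\]
By Cauchy--Schwarz, the degree-four functions $L(s)=\zeta(s)^4$ and $L(s)=L(s,f)^2$ satisfy
\begin{equation}\label{eq:32}
\int_0^T|L(\tfrac12+it)|^2dt\ll T^{3/2+\ve}.
\end{equation}
For $\zeta(s)^4$, this exponent stood from 1978 until the recent work of de Faveri and Pandey \cite{dFP}.

The deduction of \eqref{eq:32} depends on the factorization of $L(s)$. For a primitive $L$-function of degree four, the approximate functional equation and the mean value theorem give only $T^{2+\ve}$. In degree three, the corresponding exponent $3/2$ has been lowered to $4/3$ by Dasgupta, Leung, and Young \cite{DLY}.

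\subsection{Mean values over quadratic fields}

Cusp forms on $\GL_2$ over a quadratic field $F$, that is, Bianchi and Hilbert modular forms, are a basic source of $L$-functions of degree four over $\Q$. The Eisenstein analogue of their mean square is the fourth moment of the Dedekind zeta function of $F$. Bruggeman and Motohashi \cite{BM1,BM2} found spectral formulae for this moment, and Qi \cite{Qi} made the formula over $\Q(i)$ explicit in terms of hypergeometric functions.

A difficulty in using such formulae is that the Gr\"ossencharakters of $F$ form a two-dimensional family, of which the characters $|\cdot|^{it}$ occupy a single line. Sharp estimates are available when one averages in both directions; see Sarnak \cite{Sarnak} and Watt \cite{Watt}, and also the moment identities of Diaconu and Garrett \cite{DG}. But a $T\times T$ square of characters cannot give less than $T^{2}$ for the line. Pointwise bounds of Weyl strength (see \cite{GLQ} for imaginary fields) give only $T^{7/3+\ve}$. We do not know of a published improvement on $T^{2+\ve}$ for general cusp forms over $F$.

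\subsection{Purpose of the paper}

We prove that \eqref{eq:32} holds for all these $L$-functions, whether or not they factorize.

\begin{thm}\label{thm:line}
Let $F$ be a real or imaginary quadratic field, and let $\pi$ be a unitary cuspidal automorphic representation of $\GL_2(\mathbb A_F)$. Then for $T\geqslant1$,
\[
\int_{-T}^T|L(\tfrac12+it,\pi)|^2dt\ll_{\pi,\ve}T^{3/2+\ve}.
\]
\end{thm}

There is no restriction on the class number, the level, the central character, or the archimedean type. The theorem follows from Theorem \ref{thm:thin}, which is a bound of Lindel\"of strength for a $T\times\sqrt T$ rectangle of characters.

The paper has an analytic part and an arithmetic part. To describe them, let $F$ be imaginary and put $P=\sqrt T$.

A cusp form has a boundary distribution on $\mathbb C$. Its integral along a circle, as a function of the center and the radius, is essentially a solution of the wave equation in $2+1$ dimensions. In the first part we show, by the local smoothing theorem of Guth, Wang, and Zhang \cite{GWZ}, that its integrals along arcs of thickness $1/P$ have square-root cancellation in $L^4$.

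In the second part we express the mean square over the rectangle through about $P^3$ such arcs. Circles depend on three parameters, so after reduction by $\SL_2(\cO)$ there is room for about $P^3$ distinct arcs. A count of matrices shows that our arcs rarely coincide, and Cauchy--Schwarz completes the proof. For real $F$, circles are replaced by hyperbolas. No spectral decomposition is used.

Several features of the argument are borrowed. The reduction of short arcs by integral matrices, and the spacing problem that follows, go back to Bombieri and Iwaniec \cite{BI} and Jutila \cite{Jutila}. Bourgain \cite{Bourgain} brought decoupling into that setting. Bounding periods through $L^4$-norms of well-chosen vectors is an idea of Bernstein and Reznikov \cite{BR}, developed by Blomer, Jana, and Nelson \cite{BJN}. For the regularity of automorphic distributions, see \cite{Schmid}. What we believe to be new is the link between thin rectangles of characters, circles, and local smoothing.

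Our proof uses the boundedness of cusp forms, so it does not cover Eisenstein series. Nor does it reach rectangles thinner than $T\times\sqrt T$. The Lindel\"of hypothesis predicts the exponent $1$ in Theorem \ref{thm:line}.

\subsection*{Convention} We write $e(x)=e^{2\pi ix}$. The number $\ve>0$ is arbitrarily small and may change from line to line.

\part*{I. Analytic Part}

\section{Main Results I: Integrals of Distributions along Arcs}

\subsection{Notation over $k$}

Let $k=\R\oplus\R\iota$, with $\iota^2=-1$ or $\iota^2=1$. Thus $k$ is $\mathbb C$ or $\R\times\R$. For $z=x+\iota y$ put
\[
\Re z=x,\quad \Im z=y,\quad \bar z=x-\iota y,\quad |z|=\sqrt{x^2+y^2},\quad \|z\|=|z\bar z|,\quad \psi(z)=e(2\Re z).
\]
We define $e^z$ by its power series, and $\log$ is its inverse near $1$. A $k$-differentiable map $\Phi$ has real Jacobian $\pm\|\Phi'\|$.

We always have $|zz'|\ll|z||z'|$. We call $z\neq0$ \emph{balanced} if $\|z\|\gg|z|^2$; this is automatic for $k=\mathbb C$. If $z$ is balanced, then so is $1/z$, and $|zz'|\asymp|z||z'|$ for all $z'$.

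Let $G=\GL_2(k)$, $G^1=\SL_2(k)$, and
\[
\rn(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad \ra(y)=\begin{pmatrix}y&\\&1\end{pmatrix}.
\]

\subsection{Bounded families of distributions}

Fix quasi-characters $\mu,\nu$ of $k^\times$ such that
\begin{equation}\label{eq:beta}
|\nu(r)|=r^\beta\quad(r>0),\qquad \beta\geqslant1.
\end{equation}
For $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G$, write $hx=(ax+b)/(cx+d)$ and
\begin{equation}\label{eq:action}
(\varrho(h)f)(hx)=\frac{\nu(\det h)}{\|\det h\|}\,\mu(cx+d)f(x).
\end{equation}
We use this formula in two cases: when $c=0$ and $f$ is in the Schwartz space $\mathscr S(k)$, and when $f\in C_c^\infty(k)$ and $cx+d$ is invertible on the support of $f$. In the second case $\varrho(h)f$ is extended by zero.

\begin{defn}
A \emph{bounded family} is an equicontinuous family $(I_g)_{g\in G}$ of tempered distributions on $k$, weakly continuous in $g$, such that in the two cases above
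\begin{equation}\label{eq:equiv}
\langle I_{gh},f\rangle=\langle I_g,\varrho(h)f\rangle.
\end{equation}
\end{defn}

In particular, for balanced $y$,
\begin{equation}\label{eq:scale}
\big|\big\langle I_g,f((\,\cdot-x)/y)\big\rangle\big|\asymp|y|^{2-\beta}\,|\langle I_{g\,\rn(x)\ra(y)},f\rangle|.
\end{equation}

\subsection{The maximal estimate}

Let $P$ be large. For a function $\varphi$ on $\R^2$, put
\[
\varphi_P(x)=\varphi(\Re x,P\Im x).
\]

\begin{defn}
A \emph{profile set of width $w$} is a set $\sV\subset C_c^\infty(\R^2)$ whose elements have uniformly bounded derivatives of each order and are supported in a common compact subset of $[-w,w]\times\R$. Its maximal function is
\[
\cM_\sV(g)=\sup_{\varphi\in\sV}|\langle I_g,\varphi_P\rangle|.
\]
\end{defn}

Cutting $\varphi_P$ into $O(P)$ pieces and applying \eqref{eq:scale} gives $\cM_\sV(g)\ll P^{\beta-1}$. On average one saves a factor $\sqrt P$.

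\begin{thm}\label{thm:max}
Let $(I_g)$ be a bounded family and $\sV$ a profile set of width $1/10$. There is a neighborhood $\Omega$ of the identity in $G^1$ such that, uniformly for $g\in G$,
\[
\int_\Omega\cM_\sV(gh)^4dh\ll P^{4\beta-6+\ve}.
\]
\end{thm}

\section{Analytic Lemmas}

\subsection{Local smoothing}

For a smooth function $\sigma$ supported in $[-\frac12,\frac12]$, define
\[
A_\sigma u(x,r)=\int_\R u(x+re^{\iota\theta})\sigma(\theta)d\theta.
\]
This is an average over an arc of a circle or of a hyperbola.

\begin{lem}[\cite{GWZ,GLMX}]\label{lem:LS}
For each $\ve>0$ there is an integer $m$ with the following property. Let $\Lambda\geqslant1$. Suppose that the Fourier transform of $u\in L^4(k)$ is supported in $|\xi|\asymp\Lambda$, or in $|\xi|\ll1$ if $\Lambda=1$. Then
\[
\bigg(\int_{1/2}^2\int_{|x|\leqslant1}|A_\sigma u(x,r)|^4dx\,dr\bigg)^{1/4}\ll_\ve\|\sigma\|_{C^m}\Lambda^{-1/2+\ve}\|u\|_{L^4}.
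\]
\end{lem}

This is the sharp local smoothing estimate in $2+1$ dimensions at the exponent $4$. Indeed, by stationary phase, $A_\sigma$ is, up to a smoothing operator, a sum of two Fourier integral operators with symbols of order $-\frac12$ and phases
\[
x\cdot\xi\pm rq(\xi),\qquad q(\xi)=(\xi_1^2-\iota^2\xi_2^2)^{1/2}.
\]
On the support of the symbols, $q$ is smooth and its Hessian has rank one. For $\iota^2=-1$ the estimate is \cite[Theorem 1.2]{GWZ}. Gao, Liu, Miao, and Xi \cite{GLMX} extended it to all operators satisfying the cinematic curvature condition, which covers both signs. The stated dependence on $\sigma$ follows from the uniform boundedness principle.

\subsection{Change of variables}

\begin{lem}\label{lem:change}
Let $\varphi$ range over a profile set. Let $\Phi$ range over smooth maps from a fixed disc $|x|\leqslant r_0$ to $k$, with uniformly bounded derivatives of each order. Suppose that the restriction of $\Im\Phi$ to the real axis is $O(1/P)$, together with all its derivatives. Then for $y_2\ll1$ the functions
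\[
(y_1,y_2)\longmapsto\varphi_P\big(\Phi(y_1+\iota y_2/P)\big)
\]
have derivatives of each order bounded uniformly in $\varphi$, $\Phi$, and $P$.
\end{lem}

\begin{proof}
It suffices to note that
\[
P\Im\Phi(y_1+\iota y_2/P)=P\Im\Phi(y_1)+y_2\int_0^1(\partial_2\Im\Phi)(y_1+\iota ty_2/P)dt.\qedhere
\]
\end{proof}

Fix a small constant $\delta_0>0$. Taking absolute values and imaginary parts entry by entry, put
\[
U=\{h\in G^1:|h-1|<\delta_0,\ |\Im h|<1/P\}.
\]
This is a $1/P$-neighborhood of a piece of $\SL_2(\R)$. Three of the entries serve as coordinates on $G^1$ near the identity, so
\begin{equation}\label{eq:volU}
\vol U\asymp P^{-3}.
\end{equation}

\begin{lem}\label{lem:thick}
For every profile set $\sV_0$ of width $1/20$ there is a profile set $\sV$ of width $1/10$, independent of $P$, such that
\[
\cM_{\sV_0}(g)\leqslant\cM_\sV(gh),\qquad(g\in G,\ h\in U).
\]
\end{lem}

\begin{proof}
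By \eqref{eq:equiv}, $\langle I_g,\varphi_P\rangle=\langle I_{gh},\varrho(h^{-1})\varphi_P\rangle$. The function $\varrho(h^{-1})\varphi_P$ is $\varphi_P(hx)$ times a function with bounded derivatives. It is supported in $|\Re x|\leqslant1/10$, $\Im x\ll1/P$. Now apply Lemma \ref{lem:change} with $\Phi(x)=hx$.
\end{proof}

\section{Proof of Theorem \ref{thm:max}: The Maximal Estimate}

\subsection{From segments to circles}

The Cayley transform
\[
\mathsf c=\begin{pmatrix}\iota&1\\-\iota&1\end{pmatrix}\in G
\]
maps $[-\frac1{10},\frac1{10}]$ onto an arc of points $e^{\iota\theta}$ with $|\theta|<0.21$. If $\Omega$ is small and $h\in\Omega$, then $\mathsf ch$ maps this segment into a curve
\[
(x-x_h)\overline{(x-x_h)}=r_h^2,
\]
with $(x_h,r_h)\in k\times\R$ close to $(0,1)$.

We claim that $h\mapsto(x_h,r_h)$ is a submersion. The real axis and these curves are zero sets of Hermitian forms $\alpha x\bar x+\bar\gamma x+\gamma\bar x+\alpha'$, with $\alpha,\alpha'\in\R$ and $\gamma\in k$. The group $G^1$ acts on this four-dimensional space and preserves the discriminant $\gamma\bar\gamma-\alpha\alpha'$. The form $\Im x$ has non-zero discriminant, and its stabilizer is $\SL_2(\R)$. Its orbit therefore has dimension three, and is open in a level set of the discriminant. After transport by $\mathsf c$, the center and the radius are local coordinates on that level set. This proves the claim.

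Shrinking $\Omega$, we may thus assume that the image of Haar measure on $\Omega$ is $\ll dx\,dr$.

Write $x=x_h+(r_h+v)e^{\iota\theta}$. The map $\theta+\iota v\mapsto(\mathsf ch)^{-1}x$ is a diffeomorphism near $0$ that preserves the real axis. By Lemma \ref{lem:change}, the function $f=\varrho(\mathsf ch)\varphi_P$ satisfies
\[
f(x)dx=\varphi'(\theta,Pv)\,d\theta\,dv,
\]
where $\varphi'$ lies in a fixed profile set of width $1/4$.

Let $\sigma$ be smooth, equal to $1$ on $[-\frac14,\frac14]$, and supported in $[-\frac12,\frac12]$. Put $\sigma_j(\theta)=\sigma(\theta)e(j\theta)$. We expand $\varphi'$ into a Fourier series in $\theta$. For every continuous $u$ and every $m$, this gives
\begin{equation}\label{eq:dom}
\bigg|\int_ku(x)f(x)dx\bigg|\ll_m\sum_{j\in\Z}(1+|j|)^{-m-2}\int_{v\ll1/P}|A_{\sigma_j}u(x_h,r_h+v)|dv.
\end{equation}
The right-hand side does not depend on $\varphi$.

\subsection{Littlewood--Paley decomposition}

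Let $\eta\in C_c^\infty(k)$ be equal to $1$ on the supports of all the functions $f$, and put $J=\eta I_{g\mathsf c^{-1}}$. By \eqref{eq:equiv},
\[
\langle I_{gh},\varphi_P\rangle=\langle J,f\rangle.
\]
Let $J=\sum_\Lambda J_\Lambda$, with $\Lambda=1,2,4,\ldots$, be a Littlewood--Paley decomposition. Thus
\[
J_\Lambda(x)=\Lambda^2\big\langle I_{g\mathsf c^{-1}},\eta\cdot\phi(\Lambda(\,\cdot-x))\big\rangle,
\]
where $\phi$ is one of two fixed Schwartz functions. The functions $y\mapsto(1+|x|)\eta(x+y/\Lambda)\phi(y)$ form a bounded subset of $\mathscr S(k)$. Hence \eqref{eq:scale} and equicontinuity give
\begin{equation}\label{eq:LP}
J_\Lambda(x)\ll\Lambda^\beta(1+|x|)^{-1},\qquad\|J_\Lambda\|_{L^4}\ll\Lambda^\beta,
\end{equation}
uniformly in $g$.

\subsection{Conclusion}

The derivatives of $f$ of order $n$ are $O(P^n)$, so $\langle J_\Lambda,f\rangle\ll_n\Lambda^\beta(P/\Lambda)^n$. The terms with $\Lambda>P^{1+\ve}$ are therefore negligible.

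For the other terms we apply \eqref{eq:dom} with $u=J_\Lambda$ and take the $L^4$-norm over $h\in\Omega$. Minkowski's inequality, Lemma \ref{lem:LS}, and \eqref{eq:LP} yield
\[
\bigg(\int_\Omega\cM_\sV(gh)^4dh\bigg)^{1/4}\ll\frac1P\sum_{\Lambda\leqslant P^{1+\ve}}\Lambda^{\beta-1/2+\ve}\ll P^{\beta-3/2+\ve},
\]
since $\beta\geqslant1$. This proves Theorem \ref{thm:max}.

\part*{II. Arithmetic Part}

\section{Main Results II: Mean Squares over Thin Rectangles}

\subsection{Notation over $F$}

Let $F$ be a quadratic field with ring of integers $\cO$, and let $k=F\otimes\R$. Fix $\pi$ as in Theorem \ref{thm:line}. Let $\mathfrak X$ be the group of unitary Hecke characters of $F$ that are unramified at all finite places. For $\chi\in\mathfrak X$ we have
\[
L(s,\pi\otimes\chi)=\sum_{\fn\subset\cO}\frac{\lambda(\fn)\chi(\fn)}{\Nm\fn^{s}},\qquad(\Re s>1).
\]
Define $\tau_\chi\in k$ by
\[
\chi_\infty(e^z)=\psi(-\tau_\chi z).
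\]
These parameters fill a discrete family of lines parallel to the real axis. The character $|\cdot|^{it}$ has parameter $-t/2\pi$.

\subsection{The Lindel\"of bound in mean square}

For $\omega\in k^\times$ define
\[
\cR(\omega,T)=\big\{\omega(t+\iota s):|t|\leqslant T,\ |s|\leqslant\sqrt T\,\big\}.
\]

\begin{thm}\label{thm:thin}
Let $\omega\in k^\times$ and $T\geqslant1$. Let $\mathcal C\subset\mathfrak X$ be a set of characters whose parameters lie in $\cR(\omega,T)$ and are at mutual distance at least $1$. Then
\[
\sum_{\chi\in\mathcal C}|L(\tfrac12,\pi\otimes\chi)|^2\ll_{\pi,\omega,\ve}T^{3/2+\ve}.
\]
\end{thm}

The set $\mathcal C$ may have $\asymp T^{3/2}$ elements, in which case this is the bound predicted by the Lindel\"of hypothesis.

To pass from sums to integrals, take the largest value on each unit interval and divide the resulting points into $O(1)$ separated sets. In this way the case $\omega=1$ gives Theorem \ref{thm:line}.

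\subsection{First application: The Picard group}

Over the Gaussian field, the choices $\omega=1$ and $\omega=i$ give the following.

\begin{cor}
Let $F=\Q(i)$, and put $L(s,\pi,p)=\sum_{(n)}\lambda(n)(n/|n|)^{4p}|n|^{-2s}$. Then each of
\[
\sum_{|p|\leqslant\sqrt T}\int_{-T}^T|L(\tfrac12+it,\pi,p)|^2dt,\qquad\sum_{|p|\leqslant T}\int_{-\sqrt T}^{\sqrt T}|L(\tfrac12+it,\pi,p)|^2dt,
\]
and $\sum_{|p|\leqslant T}|L(\frac12,\pi,p)|^2$ is $O(T^{3/2+\ve})$.
\end{cor}

\subsection{Second application: $L$-functions of degree four over $\Q$}

\begin{cor}\label{cor:four}
The bound \eqref{eq:32} holds for the following $L$-functions of unitary cuspidal representations over $\Q$:
\begin{itemize}
\item[(1)] $L(s,\Pi)$, where $\Pi$ is on $\GL_4$ and is isomorphic to a non-trivial quadratic twist of itself;
\item[(2)] $L(s,\pi_1\times\pi_2)$, where $\pi_1,\pi_2$ are on $\GL_2$, and $\pi_2$ is induced from a quadratic field from which $\pi_1$ is not induced.
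\end{itemize}
\end{cor}

\begin{cor}\label{cor:sigma}
Write $L(s,\pi)=\sum_{m\geqslant1}c(m)m^{-s}$. For fixed $2/3<\sigma<1$,
\[
\lim_{T\to\infty}\frac1T\int_0^T|L(\sigma+it,\pi)|^2dt=\sum_{m=1}^\infty\frac{|c(m)|^2}{m^{2\sigma}}.
\]
\end{cor}

The classical range in degree four is $\sigma>3/4$.

\section{Preliminaries for the Proof of Theorem \ref{thm:thin}}

\subsection{Dirichlet polynomials}\label{sec:poly}

The Gelbart--Jacquet lift \cite{GJ} and Rankin--Selberg theory give
\begin{equation}\label{eq:fourth}
\sum_{\Nm\fn\leqslant x}|\lambda(\fn)|^4\ll x^{1+\ve}.
\end{equation}

The analytic conductor of $\pi\otimes\chi$ is $O((1+|\tau_\chi|)^4)$. We use the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK}, with a dyadic partition of unity and with the weight left as a Mellin integral. For $\tau_\chi\ll T$ it gives
\begin{equation}\label{eq:AFE}
L(\tfrac12,\pi\otimes\chi)\ll1+T^\ve\sum_M\int_{-T^\ve}^{T^\ve}\bigg|\sum_\fn\frac{\lambda(\fn)\chi(\fn)}{\Nm\fn^{1/2+iv}}V_0\Big(\frac{\Nm\fn}M\Big)\bigg|dv.
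\end{equation}
Here $V_0\in C_c^\infty(\R_+)$ is fixed, and $M$ runs through the powers of $2$ with
\begin{equation}\label{eq:length}
1\leqslant M\leqslant T^\ve(1+|\tau_\chi|)^2.
\end{equation}

Put $\delta=1/100$. Write $\fn=n\fa^{-1}$, where $\fa$ runs through fixed representatives of the ideal classes and $n\in\fa$ is taken modulo units. Then $\chi(\fn)=\chi(\fa)^{-1}\chi_\infty(n)^{-1}$. Choose a smooth fundamental domain for the units consisting of balanced elements, and then a finite smooth partition of unity on $k^\times$. The inner sum in \eqref{eq:AFE} becomes a linear combination, with bounded coefficients, of $O(1)$ values $S(\tau_\chi-v/2\pi)$, where
\begin{equation}\label{eq:S}
S(\tau)=\sum_{n\in\fa}\frac{\lambda(n\fa^{-1})}{\|n\|^{1/2}}V\Big(\log\frac nN\Big)\psi\Big(\tau\log\frac nN\Big).
\end{equation}
Here $N\in k^\times$ is balanced with $|N|^2\asymp M$, and $V$ belongs to a fixed finite set of smooth functions supported in $|z|\leqslant\delta$. The sum is over $n$ with $n/N$ near $1$. Neither $N$ nor $V$ depends on $\chi$ or $v$.

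\subsection{The automorphic distribution}

Put $\widehat f(y)=\int_kf(x)\psi(xy)dx$.

\begin{lem}\label{lem:dist}
For each $\fa$ there are quasi-characters $\mu,\nu$ satisfying \eqref{eq:beta}, a bounded family $(I_g)$, and a subgroup $\Gamma$ of finite index in $\SL_2(\cO)$ with the following properties. We have $I_{\gamma g}=I_g$ for $\gamma\in\Gamma$. The center of $G$ acts on $I_g$ by a unitary character. For $f\in\mathscr S(k)$,
\begin{equation}\label{eq:Fourier}
\langle I_{\ra(y)},f\rangle=\sum_{n\in\fa\smallsetminus\{0\}}\frac{\lambda(n\fa^{-1})}{\|n\|^{1/2}}\,\nu(ny)\widehat f(ny).
\end{equation}
\end{lem}

\begin{proof}
In the finite part of $\pi$, take the diagonal translate of the newvector whose Whittaker function at $\ra(n)$ is proportional to $\lambda(n\fa^{-1})\|n\|^{-1/2}$. Together with a smooth vector $\xi\in\pi_\infty$ it gives a cusp form. Let $\phi_\xi$ be its restriction to $G$. It is left invariant under a congruence subgroup $\Gamma$. Since $\pi$ is cuspidal and unitary, $\sup_g|\phi_\xi(g)|$ is bounded by a Sobolev norm of $\xi$; see \cite[\S2.4]{MV}.

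By \cite[\S\S5, 6]{JL}, $\pi_\infty$ is a quotient of a normalized induced representation $\operatorname{Ind}(\mu_1,\mu_2)$, in which $|\mu_2|$ is at each place a non-negative power of the absolute value. For an irreducible induced representation one may order the two characters at will. For a discrete series this is the order that makes it a quotient.

We attach to a vector $\xi$ of the induced representation the function
\[
f(x)=\xi\left(\left(\begin{smallmatrix}&-1\\1&\end{smallmatrix}\right)\rn(-x)\right).
\]
In this model $\mathscr S(k)$ embeds continuously, and the action is \eqref{eq:action} with $\nu=\mu_2\|\cdot\|^{1/2}$. Thus \eqref{eq:beta} holds, and $\langle I_g,f\rangle=\phi_f(g)$ defines a bounded family.

The Whittaker functional of $\pi_\infty$ pulls back to a non-zero multiple of the Jacquet integral (see \cite{CHM}), which on $\mathscr S(k)$ is $f\mapsto\widehat f(1)$. The Whittaker function of $f$ at $\ra(y)$ is therefore proportional to $\nu(y)\widehat f(y)$. After rescaling $I_g$, the Fourier expansion of $\phi_f$ is \eqref{eq:Fourier}.
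\end{proof}

\subsection{A spacing lemma}\label{sec:spacing}

From now on $T$ is large, $P=\sqrt T$, and $\omega$ lies in a fixed compact subset of $k^\times$. Let $X\in k^\times$ be balanced, with $T^{-1}\leqslant|X|\leqslant T$. For $|z|\leqslant7\delta$ put
\begin{equation}\label{eq:gz}
\rho=\frac{\iota}{\omega P},\qquad g_z=\begin{pmatrix}e^{z/2}&\\&e^{-z/2}\end{pmatrix}\ra(X)\,\rn(1)\,\ra(\rho).
\end{equation}
For $\gamma\in\SL_2(\cO)$, let $m(\gamma)$ be the measure of the set of pairs $(z,z')$ with
\begin{equation}\label{eq:coincide}
g_z^{-1}\gamma g_{z'}\in UU^{-1}.
\end{equation}

\begin{lem}\label{lem:spacing}
We have
\[
P^3\sum_{\gamma\in\SL_2(\cO)}m(\gamma)\ll T^\ve+|X|^{-2}+|X|^2/P.
\]
\end{lem}

\begin{proof}
Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, and put
\[
A=ae^{(z'-z)/2},\quad B=bX^{-1}e^{-(z+z')/2},\quad C=cXe^{(z+z')/2},\quad D=de^{(z-z')/2}.
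\]
With $Y=C+D$ and $E=A+B-C-D$, we have
\[
g_z^{-1}\gamma g_{z'}=\begin{pmatrix}A-C&E/\rho\\\rho C&Y\end{pmatrix}.
\]
Assume \eqref{eq:coincide}. Then this matrix is $1+O(\delta_0)$, and its entries have imaginary parts $O(1/P)$. In particular, $Y$ is close to $1$, and
\begin{equation}\label{eq:sizes}
E\ll1/P,\qquad C\ll P,\qquad A,\,-B,\,-D=C+O(1).
\end{equation}

\emph{The variable $z$.} Fix $z'$. The quantity $E$ is confined to the set $E/\rho\ll1$, $\Im(E/\rho)\ll1/P$, which has area $O(P^{-3})$. The derivative $\partial E/\partial z=-Y-E/2$ is close to $-1$. Moreover, a value of $E$ determines $e^{z/2}$ through a quadratic equation with invertible leading coefficient, so it is taken at most four times. Hence
\begin{equation}\label{eq:zmeas}
\text{for each $z'$, the admissible $z$ have measure $O(P^{-3})$.}
\end{equation}

\emph{The variable $z'$.} The product
\[
Q(z')=(A+B)(C+D)=acXe^{z'}+ad+bc+bdX^{-1}e^{-z'}
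\]
does not depend on $z$. Since $Q=Y(Y+E)$, we have
\begin{equation}\label{eq:Q}
Q(z')\ll1,\qquad\Im Q(z')\ll1/P.
\end{equation}
By \eqref{eq:sizes}, its derivative is
\begin{equation}\label{eq:Qprime}
Q'(z')=AC-BD=(Y+E)C-BY=2YC+O(1).
\end{equation}

Let $Z_0$ be a large constant. We distinguish two cases.

\emph{Case 1: $Z<|cX|\leqslant2Z$, where $Z_0\leqslant Z\ll P$.} Here $|\rho C|\asymp Z/P$ and $\Im(\rho C)\ll1/P$. It follows that $C$ is balanced, and that
\[
\Im(\omega^{-2}C^2)=\pm2P^2\Re(\rho C)\Im(\rho C)\ll Z.
\]
By \eqref{eq:Qprime}, $\|Q'\|\gg Z^2$. Since $ac\neq0$, each value of $Q$ is taken at most four times. Thus \eqref{eq:Q} confines $z'$ to a set of measure $O(Z^{-2}P^{-1})$, and \eqref{eq:zmeas} gives
\[
P^3m(\gamma)\ll Z^{-2}P^{-1}.
\]

Next we count the matrices. We have $ad=AD=-C^2+O(Z)$, so
\[
|ad|\asymp Z^2,\qquad\Im(\omega^{-2}ad)\ll Z.
\]
There are $O(Z^3)$ such elements of $\cO$. Both $ad$ and $bc=ad-1$ are non-zero, and all entries of $\gamma$ are $O(T^2)$. By the divisor bound, each value of $ad$ arises from $O(T^\ve)$ matrices; the units cost only a power of $\log T$. These matrices contribute $O(T^\ve Z/P)$, and the sum over dyadic $Z$ is $O(T^\ve)$.

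\emph{Case 2: $|cX|\leqslant Z_0$.} By \eqref{eq:sizes}, we have $a,d\ll1$ and $b\ll|X|$. There are $O(|X|^{-2})$ such matrices with $c\neq0$, and $O(1)$ with $b=c=0$. Each of them contributes $O(1)$ by \eqref{eq:zmeas}.

Finally, let $c=0$ and $b\neq0$. Then $d$ is one of $O(1)$ units, and $Q=1+bdX^{-1}e^{-z'}$. By \eqref{eq:Q}, the point $e^{-z'}$ lies in a strip of width $O(|X|/(P|b|))$. The contribution is
\[
\ll\sum_{0<|b|\ll|X|}\frac{|X|}{P|b|}\ll\frac{|X|^2}P.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:thin}: The Lindel\"of Bound in Mean Square}

\subsection{Setup}

Let $S(\tau)$ be as in \eqref{eq:S}. We prove two estimates, both uniform for $\omega$ in a compact subset of $k^\times$.

\begin{prop}\label{prop:short}
If $1\ll|N|\leqslant T^{3/4}$, then
\[
\int_{2\cR(\omega,T)}|S(\tau)|^2d\tau\ll T^{3/2+\ve}.
\]
\end{prop}

\begin{prop}\label{prop:long}
Let $\cR^*(\omega,T)=\{\omega(t+\iota s):|t-T|\leqslant\delta T,\ |s|\leqslant\sqrt T\}$. Put $X=T\omega/N$, and assume that $T^{-1}\leqslant|X|\leqslant T$. Then
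\[
\int_{\cR^*(\omega,T)}|S(\tau)|^2d\tau\ll T^{3/2+\ve}\big(1+|X|^{-1}+|X|T^{-1/4}\big).
\]
\end{prop}

Fix a non-zero, even, smooth function $\kappa_0\geqslant0$ supported in $[-\delta,\delta]$, and put
\[
\kappa(z)=\kappa_0(T\Re(\omega z))\,\kappa_0(P\Im(\omega z)).
\]
For $\tau=\omega(t+\iota s)$ we have $\Re(\tau z)=t\Re(\omega z)+\iota^2s\Im(\omega z)$. Hence $\widehat\kappa(\tau)\gg(TP)^{-1}$ on $2\cR(\omega,T)$. By Plancherel's theorem, every compactly supported distribution $\Theta$ on $k$ satisfies
\begin{equation}\label{eq:Planch}
\int_{2\cR(\omega,T)}|\langle\Theta,\psi(\pm\tau\,\cdot)\rangle|^2d\tau\ll(TP)^2\int_k|\langle\Theta,\kappa(\,\cdot-z)\rangle|^2dz.
\end{equation}

\subsection{Short polynomials}

We prove Proposition \ref{prop:short}. Let
\[
\mathcal B=\{z:|\Re(\omega z)|\leqslant1/T,\ |\Im(\omega z)|\leqslant1/P\}.
\]
Apply \eqref{eq:Planch} and open the square. Only pairs $n,n'$ with $\log(n'/n)\in\mathcal B$ occur. Since $P^2=T$, such a pair satisfies $n'-n\in c_0n\mathcal B$, for a constant $c_0$. Let $r(n)$ be the number of points of $\fa$ in $c_0n\mathcal B$. Then
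\[
\int_{2\cR(\omega,T)}|S(\tau)|^2d\tau\ll\frac{TP}{|N|^2}\sum_n|\lambda(n\fa^{-1})|^2r(n),
\]
with $n$ restricted as in \eqref{eq:S}. By Cauchy--Schwarz and \eqref{eq:fourth}, it suffices to prove
\begin{equation}\label{eq:r}
\sum_nr(n)^2\ll|N|^2\log T.
\end{equation}

The parallelogram $c_0n\mathcal B$ is symmetric about $0$. It has area $O(|N|^2/(TP))=O(1)$ and diameter $O(H)$, where $H=|N|/P$. So either $r(n)\ll1$, or its lattice points are consecutive multiples of a single vector. Let $j(l)$ be the largest rational integer that divides $l$ in $\fa$. In both cases,
\[
r(n)^2\ll1+\sum_{0\neq l\in\fa\cap c_0n\mathcal B}j(l).
\]

For a given $l\neq0$, the condition $l\in c_0n\mathcal B$ implies $\Re(\omega l\bar n)\ll|N|^2/T$. This confines $n$ to a strip of width $O(|N|^2/(T|l|))$. Therefore
\begin{align*}
\sum_nr(n)^2&\ll|N|^2+\sum_{0<|l|\ll H}j(l)\Big(|N|+\frac{|N|^3}{T|l|}\Big)\\
&\ll|N|^2+\Big(|N|H^2+\frac{|N|^3H}T\Big)\log T.
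\end{align*}
Since $|N|\leqslant T^{3/4}$, this gives \eqref{eq:r}.

\subsection{Application of stationary phase}

We turn to Proposition \ref{prop:long}. For $\tau\in\cR^*(\omega,T)$ write $\tau=T\omega e^u$, so that $|u|\leqslant2\delta$. By \eqref{eq:Fourier} and Fourier inversion,
\[
S(\tau)=\langle I_{\ra(1/N)},f\rangle,\qquad f(x)=\int_kV_1(w)\psi(\tau w-xe^w)dw,
\]
where $V_1(w)$ is a constant multiple of $V(w)\nu(e^w)^{-1}\|e^w\|$.

Suppose first that $x$ is not of the form $T\omega e^z$ with $|z|\leqslant5\delta$. Then $|\tau-xe^w|\gg T+|x|$ on the support of $V_1$. By partial integration, $f$ and its derivatives are $O((T+|x|)^{-n})$ for every $n$. As $(I_g)$ is equicontinuous, we may smoothly restrict $f$ to the points $x=T\omega e^z$ with $|z|\leqslant6\delta$, at the cost of a negligible error.

At these points, the change $w\to w+u-z$ gives
\[
f(T\omega e^z)=T^{-1}\psi(\tau u-\tau)\,\psi(-\tau z)K(z,u),
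\]
where
\[
K(z,u)=T\int_kV_1(w+u-z)\,\psi\big(T\omega e^u(1+w-e^w)\big)dw.
\]
For every $|u|\leqslant3\delta$, the only critical point of the phase in $|w|\leqslant10\delta$ is $w=0$. It is non-degenerate, and the critical value is $0$. By stationary phase in two real variables \cite[\S7.7]{Hormander}, all derivatives of $K$ in $(z,u)$ are bounded uniformly in $T$.

To separate $u$ from $z$, we insert a smooth cutoff in $u$ and expand into a Fourier series in $u$. Rescaling by \eqref{eq:scale}, we obtain
\begin{equation}\label{eq:sep}
|S(\tau)|\ll T^{-10}+T^{1-\beta}\sum_{j\in\Z^2}(1+|j|)^{-3}|\langle\Theta_j,\psi(-\tau\,\cdot)\rangle|,
\end{equation}
where
\[
\langle\Theta_j,\phi\rangle=\langle I_{\ra(X)},(W_j\phi)\circ\log\rangle.
\]
The functions $W_j$ do not depend on $\tau$. They are supported in $|z|\leqslant6\delta$ and have uniformly bounded derivatives of each order.

\subsection{Reduction to arcs}

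By \eqref{eq:Planch}, we must estimate $\langle\Theta_j,\kappa(\,\cdot-z)\rangle$. This vanishes unless $|z|\leqslant7\delta$. It is the value of $I_{\ra(X)}$ on the function
\begin{equation}\label{eq:arc}
x\longmapsto W_j(\log x)\,\kappa(\log x-z).
\end{equation}

Put $x=e^z(1+\rho y)$, with $\rho$ as in \eqref{eq:gz}. On the support of \eqref{eq:arc} we have $y\ll1$, and
\[
\omega(\log x-z)=\frac{\iota y}P+\frac{R(y)}{P^2},
\]
where $R$ has uniformly bounded derivatives. Since $T=P^2$,
\[
\kappa(\log x-z)=\kappa_0\big(\iota^2P\Im y+\Re R(y)\big)\,\kappa_0\big(\Re y+\Im R(y)/P\big).
\]
Thus \eqref{eq:arc} equals $\varphi_P(y)$, where $\varphi$ lies in a fixed profile set $\sV_0$ of width $1/20$.

The matrix $\ra(X)\rn(e^z)\ra(e^z\rho)$ differs from $g_z$ by a central element. So \eqref{eq:scale} gives
\[
\langle\Theta_j,\kappa(\,\cdot-z)\rangle\ll P^{\beta-2}\cM_{\sV_0}(g_z).
\]
We combine this with \eqref{eq:Planch} and \eqref{eq:sep}. As $T^{2-2\beta}(TP)^2P^{2\beta-4}=P^{6-2\beta}$, the result is
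\begin{equation}\label{eq:toM}
\int_{\cR^*(\omega,T)}|S(\tau)|^2d\tau\ll1+P^{6-2\beta}\int_{|z|\leqslant7\delta}\cM_{\sV_0}(g_z)^2dz.
\end{equation}

\subsection{Application of the maximal estimate}

Let $\sV$ be given by Lemma \ref{lem:thick}. The function $\cM_\sV$ is left $\Gamma$-invariant. All the $g_z$ lie in the coset $G_0=G^1g_0=g_0G^1$, to which we transport the Haar measure of $G^1$. The volume of $\Gamma\backslash G_0$ is finite and independent of $g_0$.

Define
\[
\Psi(g)=\frac1{\vol U}\sum_{\gamma\in\Gamma}\int_{|z|\leqslant7\delta}\mathbf 1_U(g_z^{-1}\gamma g)dz.
\]
We average Lemma \ref{lem:thick} over $h\in U$, fold the integral, and apply Cauchy--Schwarz:
\begin{equation}\label{eq:CS}
\int_{|z|\leqslant7\delta}\cM_{\sV_0}(g_z)^2dz\leqslant\int_{\Gamma\backslash G_0}\cM_\sV^2\,\Psi\leqslant\bigg(\int_{\Gamma\backslash G_0}\cM_\sV^4\bigg)^{1/2}\bigg(\int_{\Gamma\backslash G_0}\Psi^2\bigg)^{1/2}.
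\end{equation}

By right invariance of the measure and Theorem \ref{thm:max},
\[
\int_{\Gamma\backslash G_0}\cM_\sV^4=\frac1{\vol\Omega}\int_{\Gamma\backslash G_0}\int_\Omega\cM_\sV(gh)^4dh\,dg\ll P^{4\beta-6+\ve}.
\]
By unfolding, \eqref{eq:volU}, and Lemma \ref{lem:spacing},
\begin{align*}
\int_{\Gamma\backslash G_0}\Psi^2&=\frac1{(\vol U)^2}\sum_{\gamma\in\Gamma}\iint\vol(g_zU\cap\gamma g_{z'}U)\,dz\,dz'\\
&\ll P^3\sum_{\gamma\in\Gamma}m(\gamma)\ll T^\ve+|X|^{-2}+|X|^2/P.
\end{align*}
So \eqref{eq:CS} is $O(P^{2\beta-3+\ve}(1+|X|^{-1}+|X|P^{-1/2}))$. Inserting this into \eqref{eq:toM} proves Proposition \ref{prop:long}.

\subsection{Conclusion}

We square \eqref{eq:AFE} and sum over $\chi\in\mathcal C$. The constant term contributes $O(T^{3/2})$. By \S\ref{sec:poly}, it remains to prove, for fixed $v$, $\fa$, $N$, and $V$, that
\begin{equation}\label{eq:final}
\sum_\chi|S(\tau_\chi-v/2\pi)|^2\ll T^{3/2+\ve}.
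\end{equation}
In view of \eqref{eq:length}, the sum is restricted to those $\chi\in\mathcal C$ with $1+|\tau_\chi|\gg|N|T^{-\ve}$.

The partial derivatives of $S$ are again of the form \eqref{eq:S}, with $V$ multiplied by a polynomial. By Sobolev's inequality on disjoint discs of radius $1/2$, we may therefore replace the sum in \eqref{eq:final} by the integral of $|S(\tau)|^2$ over
\begin{equation}\label{eq:region}
\tau\in2\cR(\omega,T),\qquad T^\ve+|\tau|\gg|N|T^{-\ve}.
\end{equation}

If $|N|\leqslant T^{3/4}$, then Proposition \ref{prop:short} gives the required bound.

Let $|N|>T^{3/4}$. We divide \eqref{eq:region} into dyadic parts $|\tau|\asymp T_1$, with $|N|T^{-\ve}\ll T_1\ll T$. Each part is covered by $O(\sqrt{T/T_1})$ sets $\cR^*(\omega',T')$, where
\[
T'\asymp T_1,\qquad\omega'=\pm\omega(1+\iota\theta),\qquad\theta\ll\sqrt T/T_1=o(1).
\]
It is enough here to let $\theta$ run through a progression whose step is a small multiple of $T_1^{-1/2}$.

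For each of these sets, $X=T'\omega'/N$ satisfies $T^{-\ve}\ll|X|\ll T_1^{1/4}$. By Proposition \ref{prop:long}, the dyadic part contributes
\[
\ll\sqrt{T/T_1}\cdot T_1^{3/2}T^\ve\ll T^{3/2+\ve}.
\]
This proves \eqref{eq:final}, and with it Theorems \ref{thm:thin} and \ref{thm:line}.

\section{Proof of Corollaries \ref{cor:four} and \ref{cor:sigma}}

\subsection{Proof of Corollary \ref{cor:four}}

In case (1), $\Pi$ is automorphically induced from a cuspidal representation $\pi$ of $\GL_2$ over a quadratic field, by \cite[Chapter 3, Theorem 4.2]{AC}. Hence $L(s,\Pi)=L(s,\pi)$.

In case (2), let $\pi_2$ be induced from the character $\chi$ of $F$. The base change $\pi_{1,F}$ is cuspidal, and $L(s,\pi_1\times\pi_2)=L(s,\pi_{1,F}\otimes\chi)$.

In both cases Theorem \ref{thm:line} applies.

\subsection{Proof of Corollary \ref{cor:sigma}}

Let $s=\sigma+it$ and $Y=T^{3/2}$. Shifting the contour in the Mellin integral for $e^{-x}$, we obtain
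\[
L(s,\pi)=\sum_{m=1}^\infty\frac{c(m)}{m^s}e^{-m/Y}-\frac1{2\pi i}\int_{(1/2-\sigma)}L(s+w,\pi)\Gamma(w)Y^wdw.
\]
By Theorem \ref{thm:line} and Minkowski's inequality, the square of the last term has integral $O(Y^{1-2\sigma}T^{3/2+\ve})$ over $0\leqslant t\leqslant T$.

By \eqref{eq:fourth}, we have $\sum_{m\leqslant x}|c(m)|^2\ll x^{1+\ve}$. The Montgomery--Vaughan mean value theorem then shows that the squared modulus of the series has integral
\[
T\sum_{m=1}^\infty\frac{|c(m)|^2}{m^{2\sigma}}e^{-2m/Y}+O(Y^{2-2\sigma+\ve}).
\]
Both error terms are $O(T^{3-3\sigma+\ve})$, which is $o(T)$ for $\sigma>2/3$. The corollary follows.

\end{document}
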